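\documentclass[aps,pra,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{Exact dynamic exponent of the superfluid-insulator transition in the Aubry-Andr\'e model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine exactly the dynamic critical exponent of noninteracting bosons in the Aubry-Andr\'e potential with golden-ratio incommensuration $\phi$. It is given by $\phi^z=(\phi^2+\sqrt{\phi^4+4\phi})/2$, or $z=2.37400\ldots$. We prove that the critical ground state flows to a hyperbolic fixed point of an exact two-parameter renormalization, and obtain the eigenvalues of that point from a trace formula. We then prove finite-size scaling of the superfluid fraction, with this $z$ and $\nu=1$. The exponent was previously known from numerical work, and its closed form was conjectured by Koch and Koci\'c. The derivation uses no scaling hypothesis and no computer assistance.
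\end{abstract}

\maketitle

\section{Introduction}

Noninteracting bosons at zero temperature all occupy the lowest one-particle level, so they cease to be superfluid when that level localizes. In a one-dimensional quasiperiodic lattice this happens at a finite potential strength, as found by Aubry and Andr\'e (AA) \cite{AA} and observed with ultracold atoms \cite{Roati}. Duality fixes the critical strength $\Delta_c=2$ and the correlation-length exponent $\nu=1$. It does not fix the dynamic exponent $z$, which depends on the arithmetic of the incommensuration \cite{Szabo,Yi}. For the golden ratio $\phi=(1+\sqrt5)/2$, Cestari, Foerster, Gusm\~ao and Continentino \cite{Cestari} obtained $z=2.374$ by collapsing numerical data for the superfluid fraction. They identified this value with the band-edge index of the Harper spectrum, also known numerically \cite{Tang}.

Renormalization has long been applied to this model \cite{Ostlund}. Rigorous semiclassical renormalization requires large continued-fraction coefficients \cite{HS}, and a recent proof of diffusive spreading at criticality also excludes the golden ratio \cite{LiYou}. The closest earlier work is that of Koch \cite{Koch}, who proved by computer that a golden-ratio renormalization has an orbit of period three. He gave numerical evidence that it governs the edge of the AA spectrum, with a three-step energy scaling factor $\mu_1=30.790\ldots$. Koch and Koci\'c \cite{KK} conjectured that $\mu_1$ is the largest root of
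\begin{equation}\label{quartic}
\mu^4-30\mu^3-24\mu^2-10\mu-1=0 .
\end{equation}
To our knowledge, neither this value nor the existence of the exponent has been derived.

Here we prove both. The relation to be established is the finite-size form $f_s\sim L^{2-z}F(L|\Delta-\Delta_c|^\nu)$ of the superfluid fraction, assumed in Ref.~\cite{Cestari} on the basis of general scaling theory \cite{Fisher}. Let
\begin{equation}\label{z}
\Lambda=\frac{\phi^2+\sqrt{\phi^4+4\phi}}{2},\qquad z=\frac{\ln\Lambda}{\ln\phi}=2.37400\ldots .
\end{equation}
We show that, for every real $y$, the limits
\begin{equation}\label{fss}
\mathcal F_\pm(y)=\lim_{L\to\infty}L^{z-2}f_s(L,\Delta=2e^{y/L}),
\end{equation}
taken along even ($+$) and odd ($-$) Fibonacci sizes, exist and are finite and positive. The same holds for $L^z$ times the width of the lowest band. In the infinite critical chain, the fraction of states within a small energy $\epsilon$ of the bottom of the spectrum obeys
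\begin{equation}\label{ids}
C^{-1}\epsilon^{1/z}\le N(\epsilon)\le C\epsilon^{1/z}.
\end{equation}

The renormalization we use is the monodromization of Buslaev and Fedotov \cite{BF}, who found that it preserves a two-parameter family of matrices. We rebuild it in Secs.~\ref{model} and \ref{rg} in the form we need. The new steps are the control of its orbits (Secs.~\ref{lin} and \ref{fix}) and the calculation of its eigenvalues (Sec.~\ref{exp}).

\section{Aubry-Andr\'e model}\label{model}

With hopping amplitude $-1$ and site energies $\Delta\cos2\pi\beta j$, a state of energy $-E$ satisfies
\begin{equation}\label{AAeq}
\psi_{j+1}+\psi_{j-1}=(E+2\lambda\cos2\pi\beta j)\psi_j,\qquad\lambda=\Delta/2 .
\end{equation}
The infinite chain has $\beta=1/\phi=\phi-1$. A ring of $L=F_n$ sites, with $F_n$ a Fibonacci number, has $\beta=\beta_n=F_{n-1}/F_n$. By \emph{criticality} we mean $\lambda=1$ and $\beta=1/\phi$.

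A small boundary twist $\Theta$ raises the ground-state energy by $f_s\Theta^2/L^2$, which defines $f_s$. If a phase $2\pi x$ is added inside the cosine, the transfer matrix around the ring has trace $P_n(E)-2(-\lambda)^L\cos2\pi Lx$, where $P_n$ is a monic polynomial independent of $x$ \cite{Chambers}. Equating the trace at $x=0$ to $2\cos\Theta$ gives
\begin{equation}\label{fs}
f_s=L^2/P_n'(E_n),\qquad P_n(E_n)=2+2(-\lambda)^L,
\end{equation}
with $E_n$ the largest root. By Floquet theory, $P_n-c$ has $L$ simple real roots whenever $|c|<2+2\lambda^L$. The \emph{lowest band} is the rightmost interval of $E$ on which $P_n$ rises from $-2-2\lambda^L$ to $2+2\lambda^L$. It carries a fraction $1/L$ of the states. All zeros of $P_n'$ are real, and none lies to the right of the left end of this band.

We embed Eq.~(\ref{AAeq}) in a family labeled by the points $p=(s,\kappa)$ of a plane,
\begin{gather}
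Y(x+\beta/2)=A(x)Y(x-\beta/2),\label{cocycle}\\
A(x)=\begin{pmatrix}(k+1)(w+\lambda\cos2\pi x)&\lambda\kappa\sin2\pi x-\tau\\ \lambda\kappa\sin2\pi x+\tau&(k-1)(w-\lambda\cos2\pi x)\end{pmatrix},\label{family}
\end{gather}
where $k=\sqrt{1+\kappa^2}$ and $\tau+i\kappa w=\sqrt{1+\lambda^2\kappa^2}\,e^{i\kappa s}$. Then $\det A=1$. On the \emph{AA line} $\kappa=0$ we have $w=s$ and $\tau=1$, and $A$ is the usual transfer matrix with $E=2s$. In terms of $\zeta=e^{2\pi ix}$, the coefficients of $\zeta^{\pm1}$ in $A$ are $\lambda$ times rank-one projections.

This family is a normal form. Let
\begin{equation}\label{B}
B(x)=B_0+\lambda(1+X_1)\cos2\pi x+\lambda X_2\sin2\pi x
\end{equation}
be real with determinant one, where $X_1$ and $X_2$ are traceless. The second harmonic of $\det B$ gives $X_1^2=X_2^2+1$ and $\tr X_1X_2=0$. If the scalar $X_1^2=k^2$ is positive, we take $X_1=\diag(k,-k)$. Then $X_2$ has only off-diagonal entries $a_1,a_2$, with $a_1a_2=k^2-1$. The other harmonics show that $B_0$ has diagonal entries $(k\pm1)w$ and off-diagonal entries $b_1,b_2$ with
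\[
a_1b_2+a_2b_1=0,\qquad -b_1b_2=1-a_1a_2(w^2-\lambda^2).
\]
Suppose that $\lambda=1$, or that $B$ is near a member of the family. Then $a_1a_2>0$ or $b_1b_2<0$, and a real diagonal conjugation gives $a_1=a_2$ and $b_1=-b_2$, which is Eq.~(\ref{family}). This reduction is locally analytic.

If instead $X_1^2\le0$, then $X_2^2<0$. The trace form has signature $(2,1)$, so $X_1=0$ and, for $\lambda=1$, also $B_0=0$. In this \emph{exceptional case} $B$ has constant complex eigenvectors.

The numbers $k$, $w$ and $\kappa\tau$ are invariant under constant conjugation, because $\tr B_0=2kw$ and $\tr B_0X_1X_2=2k\kappa\tau$. The map $p\mapsto(k,w,\kappa\tau)$ is an immersion. Hence distinct nearby points are not conjugate, and no nonzero tangent vector is an infinitesimal constant conjugation.

Let $\pi\rho$ be the mean counterclockwise angle per step by which Eq.~(\ref{cocycle}) turns real vectors, averaged over $x$. We choose the angle continuously in $p$, so that on the AA line $\rho$ is the fraction of states with energy below $-E$. We use the following standard facts, valid at irrational $\beta$ \cite{Herman,Johnson}. The rotation number $\rho$ is jointly continuous in $A$ and $\beta$. The matrix $A$ is \emph{uniformly hyperbolic}, meaning that its products grow exponentially and uniformly in $x$, if and only if there is no nonzero bounded two-sided orbit. In that case there is a continuous invariant field of real lines, and $\rho$ is locally constant in $A$. On the AA line this happens exactly outside the spectrum.

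We represent a variation of $A$ by the symmetric matrix
\[
\xi=\delta A\,A^{-1}J,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
A variation with $\xi\ge0$ turns image vectors clockwise, so it cannot raise $\rho$. This is monotonicity in the sense of Ref.~\cite{AK}. For $\delta A=\partial_sA$ one has $\det\xi=\kappa^2(1+\lambda^2\kappa^2)$, and $\xi=\diag(2,0)$ at $\kappa=0$. Thus $\xi>0$ for $\kappa\ne0$. When $s$ increases by $2\pi/|\kappa|$, an image vector runs once clockwise around an ellipse, and $\rho$ drops by $2$. For a product of two consecutive matrices the $s$-variation is positive definite even at $\kappa=0$. Consequently $\rho$ is locally nonincreasing in a whole cone of directions around $\partial_s$.

At criticality, therefore, $\{\rho>0\}=\{s<s_c(\kappa)\}$ for a locally Lipschitz function $s_c$. We call its graph $\cE$ the \emph{edge line}. It meets the AA line at the ground-state point $p_0=(E_c/2,0)$, with $E_c>0$. On $\cE$ we have $\rho=0$, and $A$ is not uniformly hyperbolic.

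We shall repeatedly use the following \emph{irreducibility}: at a point of $\cE$, no 1-periodic field of complex lines, analytic on the real axis, is invariant. Suppose that a periodic vector $v(x)\neq0$ spans such a field, with multiplier $\mu(x)$ of winding number $j$. For small $t$, the Lyapunov exponent on $\mathrm{Im}\,x=t$ is then $|c-2\pi jt|$. Here $c=0$, since otherwise $A$ would be uniformly hyperbolic. Now $\zeta A$ is a polynomial in $\zeta$ equal to a projection at $\zeta=0$. Subharmonicity \cite{Herman} bounds the exponent below by $2\pi t$, so $j\ne0$.

On the other hand, the real zeros of $\det(v,\bar v)$ are invariant under the shift by $\beta$, so this function vanishes everywhere or nowhere. In the first case the lines are real, and $j=0$. In the second, $(\mathrm{Re}\,v,\mathrm{Im}\,v)$ conjugates $A$ to a rotation-dilation of degree $\pm j$. But $A$ is homotopic to a constant, as is seen on the AA line, so again $j=0$. This contradiction proves irreducibility.

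\section{Exact renormalization}\label{rg}

Let $1/2<\beta<1$. For small $|\zeta|$, the matrices $\zeta A$ and $\zeta A^{-1}$ are close to $\lambda$ times two complementary projections, so each contracts a cone of directions. The contraction principle gives a unimodular matrix $K(x)$, holomorphic in $\zeta$ near $0$, such that
\[
K(x+\beta/2)^{-1}A(x)K(x-\beta/2)=\diag(\mu,\mu^{-1}),\qquad \mu=\lambda\zeta^{-1}\exp\sum_{n\ge1}c_n\zeta^n .
\]
For large $\mathrm{Im}\,x$, Eq.~(\ref{cocycle}) then has the matrix solution
\begin{gather}
\Phi_+=K\diag(g,g^{-1}),\qquad g=\exp\left[\frac{-i\pi x^2+x\ln\lambda}{\beta}+h(x)\right],\label{Phi}\\
h(x)=\sum_{n\ge1}c_n\frac{e^{2\pi inx}-\sum_{l\ge1}\vartheta(n\beta-l)e^{2\pi ilx/\beta}}{2i\sin\pi n\beta}.\nonumber
\end{gather}
The smooth cutoff $\vartheta$ equals one near $0$ and is supported in $(-1/4,1/4)$. It removes the small denominators, and $h\to0$ as $\mathrm{Im}\,x\to\infty$ in vertical strips. We construct $\Phi_-$ in the lower half-plane in the same way. Both solutions are holomorphic in $(p,\lambda)$ and Lipschitz in $\beta$. For $K$, the Lipschitz bound follows from the contraction estimate and Cauchy's inequality on a smaller disk.

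An entire vector solution $Y$ is called \emph{minimal} \cite{BF} if the $\beta$-periodic vectors $\Phi_\pm^{-1}Y$ stay bounded as $\mathrm{Im}\,x\to\pm\infty$. Minimal solutions are the sections of a holomorphic rank-two bundle with trivial determinant on the sphere $(\mathbb C/\beta\mathbb Z)\cup\{\pm i\infty\}$. By the Birkhoff-Grothendieck theorem \cite{Groth}, such a bundle is $\mathcal O(n)\oplus\mathcal O(-n)$. We call $p$ \emph{regular} if $n=0$, or equivalently if no nonzero minimal solution vanishes at $x=0$.

At a regular point there is a unique matrix $W_0$ of minimal solutions with $W_0(0)=1$. It is unimodular, and real for real $x$. It solves an invertible linear gluing problem whose coefficients are $A$ and $\Phi_\pm$ on fixed compact sets of $x/\beta$. Regularity is therefore an open condition, and $W_0$ is holomorphic in $(p,\lambda)$ and Lipschitz in $\beta$.

Put $W=W_0Q$, where $Q$ is a real constant matrix with $\det Q=\pm1$, and define
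\begin{equation}\label{mono}
A'(x/\beta)=W(x+1/2)^{-1}W(x-1/2).
\end{equation}
By Eq.~(\ref{cocycle}), $A'$ is entire and 1-periodic. Since $\Phi_\pm^{-1}W$ have invertible limits, Eq.~(\ref{Phi}) shows that $e^{\pm2\pi ix}A'(x)$ tends to $\lambda^{1/\beta}$ times a rank-one projection at $\pm i\infty$. So $A'$ has the form (\ref{B}). At a regular point of $\cE$ the exceptional case cannot occur, because $W$ would carry a constant eigenvector to an invariant line field of $A$. Near such a point we can thus choose $Q$ so that $A'$ is a member $p'=R(p)$ of the family. The matrix $W(\beta x)^{-1}$ solves Eq.~(\ref{cocycle}) for $A'$ with step $1/\beta$. The new parameters are
\begin{equation}\label{params}
\beta'=1/\beta-1,\qquad\lambda'=\lambda^{1/\beta},
\end{equation}
so criticality is preserved.

We now show that $p_0$ is regular. The argument rests on the positivity of the Harper operator along the imaginary axis, where it becomes the operator considered in Ref.~\cite{HKT}. At $p_0$ a solution has the form $Y(x)=(\psi(x+\beta/2),\psi(x-\beta/2))^T$, with
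\begin{equation}\label{scalar}
\psi(x+\beta)+\psi(x-\beta)=(E_c+2\cos2\pi x)\psi(x).
\end{equation}
If $Y$ is minimal, Eq.~(\ref{Phi}) gives $\psi=O(e^{\pi|\mathrm{Im}\,x|})$ for $|\mathrm{Re}\,x|\le\beta$. Suppose that $\psi(a)=\psi(-a)=0$ for some $0<a\le\beta/2$, and set
\[
G(x)=[\cos(2\pi x/\beta)-\cos(2\pi a/\beta)]^{-1}.
\]
Multiply Eq.~(\ref{scalar}) by $G(x)\overline{\psi(-\bar x)}$ and integrate over $x=it$. Shift the contours of the two terms on the left by $\mp\beta/2$. The zeros of $\psi$ cancel the poles of $G$, including the double poles when $a=\beta/2$, and the integrands decay because $\beta<1$. The result is
\[
\int G(\tfrac\beta2+it)\sum_\pm|\psi(\pm\tfrac\beta2+it)|^2dt=\int G(it)(E_c+2\cosh2\pi t)|\psi(it)|^2dt .
\]
The weight is negative on the left and positive on the right, so $\psi=0$. The case $a=\beta/2$ proves regularity.

The other values of $a$ determine how $\rho$ transforms. Let $\Omega$ be the mean rate at which $W_0(x)$ winds vectors as $x$ moves along the real axis. Its inverse and its rows wind at the rate $-\Omega$. Equations (\ref{cocycle}) and (\ref{mono}) give
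\[
\pi\rho(p)=\beta\Omega+2\pi n_1,\qquad\pi\rho(p')=-\Omega\det Q+2\pi n_2 .
\]
The integers $n_1,n_2$ compare the lifts to angles of the two sides of those equations, so they are locally constant in $(p,\beta,\lambda)$. At $p_0$ the rows of $W_0$ are $\Psi(x\pm\beta/2)$, where $\Psi=(\psi_1,\psi_2)$. We have just shown that $\Psi(a)$ and $\Psi(-a)$ are never parallel for $0<a\le\beta/2$. Thus $\Psi$ turns by less than $\pi$ across $[-\beta/2,\beta/2]$. Since $\det W_0\neq0$, the same holds for every interval of length $\beta$. Hence $|\beta\Omega|\le\pi$, and $\rho(p_0)=0$ forces $n_1=0$ and $\Omega(p_0)=0$.

If $\kappa'\ne0$, conjugation by $\diag(1,-1)$ and shifts of $s'$ by $2\pi/\kappa'$ let us arrange $\det Q=-1$ and $n_2=0$. If $\kappa'=0$, both hold automatically. Indeed, near the AA line the lower left entry of $A$ is positive, so $0\le\rho\le1$ there, while $\Omega$ takes positive values arbitrarily near $p_0$. We have obtained a branch of $R$ with
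\begin{equation}\label{rho}
\det W=-1,\qquad\rho(R(p))=\rho(p)/\beta .
\end{equation}
These relations persist under continuation in all parameters. From now on $R$ denotes this branch and its continuations.

\section{Linearized transformation}\label{lin}

In this section and the next two we work at criticality. Put $M(u)=A(u+1/2)$ and $Z(u)=W(u+\phi/2)^{-1}$. Equations (\ref{cocycle}) and (\ref{mono}) become
\begin{equation}\label{Z}
Z(u-\beta)=Z(u)M(u),\qquad Z(u)=M'(\phi u)Z(u-1).
\end{equation}
In particular, $Z$ and its derivatives with respect to $p$ grow at most exponentially in horizontal strips.

Let $V_0$, $V_1$ and $V_2$ be the spaces of complex scalars, vectors and symmetric matrices. A $2\times2$ matrix $U$ acts on them by $U\cdot\xi=\xi$, $U\xi$ and $U\xi U^T$, respectively. On $V_1$ and $V_2$ we use the bilinear forms $\langle\,,\rangle$ given by $\det(\xi_1,\xi_2)$ and by the polarization of $\det\xi$. On $V_m$ the form has symmetry $(-1)^m$ and is multiplied by $(\det U)^m$ under the action. For entire 1-periodic functions with values in $V_m$, define
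\[
(d\eta)(u)=\eta(u)-M(u)\cdot\eta(u-\beta),
\]
and let $H_m$ be the space of such functions modulo the range of $d$. Thus $H_2$ describes variations $\xi=\delta M\,M^{-1}J$ modulo changes of gauge.

To find the dimension of $H_m$, we look at the two ends of the cylinder. The golden ratio is Diophantine, so we may drop the cutoff in $h$ without changing the minimal solutions. Then $K\diag(e^h,e^{-h})$ is a periodic frame, holomorphic and invertible at the upper end. In this frame, with $\zeta=e^{2\pi iu}$, the operator $d$ splits into
\[
f(\zeta)\mapsto f(\zeta)-(-\zeta)^jf(e^{-2\pi i\beta}\zeta),\qquad j=-m,-m+2,\dots,m .
\]
For $j\ne0$, a Neumann series inverts this map on functions holomorphic in a small punctured disk. For $j=0$, its range consists of the functions with zero constant term. In every case $f$ is regular at $\zeta=0$ if and only if its image has a pole of order at most $\max(-j,0)$. The lower end is similar.

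Let $C_m$ be the space of entire periodic functions that obey these pole bounds at both ends. Its dimension is $\dim V_m+2m$. Given $\xi$, we can solve $d\eta=\xi$ at each end up to regular terms, and then choose an entire periodic $\eta$ with those two principal parts. Then $\xi-d\eta\in C_m$. Moreover, $d\eta\in C_m$ if and only if $\eta$ is constant. Therefore $H_m=C_m/dV_m$ and $\ker d\subset V_m$. By Eq.~(\ref{family}), no nonzero constant vector is fixed by every $A(x)$, and no nonzero traceless constant matrix commutes with every $A(x)$. Hence
\begin{equation}\label{dim}
\ker d=0,\qquad\dim H_m=2m\qquad(m=1,2).
\end{equation}
For $m=0$, both $\ker d$ and $H_0$ are represented by the constants.

Let $T_m\subset H_m$ consist of the classes for which $\xi=d\eta^\pm$ can be solved exactly near each end. Then $T_1=H_1$. For $m=2$ the conditions are
\[
\ell_\pm(\xi)\equiv\int_\pm\langle\sigma_\pm,\xi\rangle\,du=0 .
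\]
Here $\int_\pm$ runs over one period far above or below the real axis. The matrix $\sigma_\pm$ is the symmetrized product of the two columns of $\Phi_\pm(u+\phi/2)$, and $d\sigma_\pm=0$. The two functionals are independent. Otherwise, multiples of $\sigma_+$ and $\sigma_-$, not both zero, would have the same Fourier coefficients and would give an entire element of $\ker d$. So $\dim T_2=2$.

A tangent vector of the $(s,\kappa)$ plane changes the frames at the ends but not the diagonal form of $A$. Its $\xi$ therefore lies in $C_2$ and satisfies $\ell_\pm(\xi)=0$. If the vector is nonzero, $\xi$ is not in $dV_2$, by Sec.~\ref{model}. Thus $T_2$ is the complexified tangent plane.

We next express the derivative $DR$ as a transfer operator. With $\Xi(u)=(1+\operatorname{erf}u)/2$, let
\[
\chi_0(u)=\Xi(u)-\Xi(u+\beta),\qquad\chi_1(u)=\Xi(u)-\Xi(u-1).
\]
These entire functions have Gaussian decay in horizontal strips, and $\chi_1>0$ on the real axis. They satisfy
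\begin{equation}\label{chi}
\sum_{n\in\mathbb Z}\chi_0(u+n\beta)=-1,\qquad\sum_{n\in\mathbb Z}\chi_1(u+n)=1,\qquad \chi_1(u)-\chi_1(u+\beta)=\chi_0(u)-\chi_0(u-1).
\end{equation}
For $i=0,1$ define
\begin{equation}\label{L}
(\cL_i\xi)(v)=\sum_{u:\ \phi u-v\in\mathbb Z}\chi_i(u)\,Z(u)\cdot\xi(u).
\end{equation}
These operators widen a strip of analyticity by the factor $\phi$. They are thus of trace class on the Hardy space of periodic functions in any strip $|\mathrm{Im}\,u|<t$. For the same reason, if $c\ne0$ and $(\cL_i-c)\xi$ is entire, then $\xi$ is entire.

For any $\eta$ of exponential growth, periodic or not, Eqs.~(\ref{Z}) and (\ref{chi}) give
\begin{equation}\label{chain}
\cL_1d\eta-d'\cL_0\eta=-\sum_u\chi_0(u-1)\,Z(u)\cdot[\eta(u)-\eta(u-1)],
\end{equation}
where the sum is as in Eq.~(\ref{L}) and $d'$ is built from $M'$. For periodic $\eta$ the right side vanishes, so $\cL_1$ induces a map $H_m\to H_m'$. Now vary $p$ and take $\eta=-Z^{-1}\delta Z\,J$. Differentiating Eq.~(\ref{Z}) and using $\det Z=-1$, we get
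\[
\xi=d\eta,\qquad\xi'(\phi u)=Z(u)\cdot[\eta(u)-\eta(u-1)] .
\]
Equation (\ref{chain}) becomes $\xi'=\cL_1\xi-d'\cL_0\eta$. Hence $DR$ is the map induced by $\cL_1$ on $T_2$.

By Eq.~(\ref{mono}), the matrices $W^{-1}\Phi_\pm$, with their columns exchanged, are unimodular diagonalizing frames for $A'$. So $Z(u)\cdot\sigma_\pm(u)=\sigma'_\pm(\phi u)$. Unfolding the sum in Eq.~(\ref{L}) gives
\begin{equation}\label{ell}
\ell'_\pm(\cL_1\xi)=\phi\,\ell_\pm(\xi).
\end{equation}

Finally, $T_1$ and $T_2$ carry a pairing, analogous to Goldman's form on spaces of representations \cite{Goldman}:
\begin{equation}\label{omega}
\omega(\xi_1,\xi_2)=\int_+\langle\eta_1^+,\xi_2\rangle\,du-\int_-\langle\eta_1^-,\xi_2\rangle\,du .
\end{equation}
The operator $1-d$ preserves $\int_\pm\langle\,,\rangle$, and so
\[
\int_\pm\left(\langle\eta_1^\pm,\xi_2\rangle+\langle\xi_1,\eta_2^\pm\rangle\right)du=\int_\pm\langle\xi_1,\xi_2\rangle\,du .
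\]
By Cauchy's theorem the right side is the same at both ends. It follows that $\omega$ is independent of the choice of $\eta^\pm$, symmetric on $T_1$, and antisymmetric on $T_2$. It vanishes when $\xi_1=d\eta$ with $\eta$ entire, so it is defined on classes.

The pairing is nondegenerate. Suppose that $\omega(\xi_1,\cdot)=0$ on $T_m$. For $m=2$, adding multiples of $\sigma_\pm$ to $\eta_1^\pm$ adds multiples of $\ell_\pm(\xi_2)$ to the right side of Eq.~(\ref{omega}). For either $m$ we can thus make that side vanish for every entire periodic $\xi_2$. Then $\eta_1^+$ and $\eta_1^-$ have the same Fourier coefficients. They form one entire function, and the class of $\xi_1$ is zero.

To transform $\omega$, write $\hat\eta=Z\cdot\eta$ and $\hat\xi=Z\cdot\xi$. Unfolding gives
\[
\int_\pm\langle\cL_0\eta_1^\pm,\cL_1\xi_2\rangle\,dv=\phi\int\chi_1(u)\sum_n\chi_0(u+n\beta)\,\langle\hat\eta_1^\pm(u+n\beta),\hat\xi_2(u)\rangle\,du ,
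\]
where the last integral runs over a full horizontal line. Up to sign, $\hat\eta_1^\pm(u+n\beta)-\hat\eta_1^\pm(u)$ is a finite sum of translates of $\hat\xi_1$. It is entire and the same at both ends, so it cancels in $\omega$. We may therefore replace $\hat\eta_1^\pm(u+n\beta)$ by $\hat\eta_1^\pm(u)$, and Eq.~(\ref{chi}) yields
\begin{equation}\label{area}
\omega'(\cL_1\xi_1,\cL_1\xi_2)=-(-1)^m\phi\,\omega(\xi_1,\xi_2).
\end{equation}
For real tangent vectors the two integrals in Eq.~(\ref{omega}) are complex conjugates. Thus $i\omega$ is a continuous real area form on the $(s,\kappa)$ plane, and \emph{$R$ multiplies it by $-\phi$}. In particular, $R$ is a local diffeomorphism that reverses orientation.

\section{Critical fixed point}\label{fix}

By Eq.~(\ref{rho}), $R$ maps $\cE$ into itself and preserves its two sides. It therefore acts on the coordinate $\kappa$ along $\cE$ by a strictly decreasing function $r$. We first show that \emph{every fixed point of $r^2$ is attracting}.

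Let $p\in\cE$ be such a point, and let $\mathcal M$ be the product of the operators $\cL_1$ at $p$ and $R(p)$, with $m=2$. Consider the cone of functions $\xi$ that are real and positive semidefinite on the real axis. If $\xi\ne0$ lies in this cone, then $\cL_1\xi$ is positive definite on the whole real axis. Otherwise, the ranges of all $Z(u)\cdot\xi(u)$ along some progression $u_0+\beta\mathbb Z$ would lie in one line. The progression is dense modulo one, so the range of $\xi$ would define an invariant analytic line field, contrary to irreducibility.

The Krein-Rutman theorem \cite{KR} states that a compact operator which maps all nonzero elements of a proper closed convex cone into its interior has an eigenvector in that interior. We obtain an entire $\xi>0$ with $\mathcal M\xi=\Lambda_2\xi$. The function $\sqrt{\det}$ is superadditive on positive $2\times2$ matrices, so
\[
\int_0^1\sqrt{\det\cL_1\xi}\,dv\ge\phi\int_0^1\sqrt{\det\xi}\,du .
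\]
Equality would require $\xi(u)$ to be proportional to $M(u)\cdot\xi(u-\beta)$. Writing $\xi=e\bar e^{\,T}+\bar ee^T$, with a fixed sign of $i\det(e,\bar e)$, we would find that the complex line of the vector $e$ is invariant. The inequality is therefore strict, and
\begin{equation}\label{bound}
\Lambda_2>\phi^2 .
\end{equation}

The class of $\xi$ is not zero. Suppose that $\xi=d\eta$, where $\eta$ can be taken real. Since $p$ is not uniformly hyperbolic, there is a nonzero bounded real orbit $Y_j=M(u_j)Y_{j-1}$, with $u_j=u_0+j\beta$. With $c_j=JY_j$, the bounded sequence $c_j^T\eta(u_j)c_j$ has increments $c_j^T\xi(u_j)c_j\ge\mathrm{const}\,|c_j|^2>0$. This forces $c_j\to0$ as $j\to\pm\infty$. A strictly increasing sequence cannot tend to zero at both ends.

By Eqs.~(\ref{ell}) and (\ref{bound}), $\ell_\pm(\xi)=0$. So $\xi$ represents a real tangent vector, an eigenvector of $DR^2$ with eigenvalue $\Lambda_2$. By Eq.~(\ref{area}) the other eigenvalue is $\phi^2/\Lambda_2<1$, and $p$ is a saddle.

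The variation of $M$ along the unstable eigenvector has the form $\xi-d\eta$. Change the gauge by $\exp(t\,\eta J^{-1})$, where $t$ is a linear coordinate along that vector. In this \emph{monotone gauge}, variations near $p$ are positive definite throughout an open cone of directions around the unstable one. No two nearby points of $\cE$ can differ by a vector in this cone, for $\rho$ would then be nonpositive around one of them. But a point close to $p$ and off the stable manifold enters the cone at $p$, or its opposite, under iteration. Hence $\cE$ coincides near $p$ with the stable manifold, and $p$ attracts along $\cE$.

We next show that $R$ can be continued along $\cE$ as long as $\kappa$ and $r(\kappa)$ stay bounded. Let $p_j\to p$ and $R(p_j)\to p'$ on $\cE$. Rescale the matrices $W_j$ to have unit supremum norm as pairs of sections of the bundles of Sec.~\ref{rg}. By Montel's theorem, a subsequence has a nonzero limit $W$. Its columns are minimal, its determinant is constant, and $W(x-1/2)=W(x+1/2)A'(x/\beta)$. If the determinant were zero, the range of $W$ would be a 1-periodic invariant analytic line field. So $p$ is regular, and $W$ defines a local branch taking $p$ to $p'$. This branch continues the previous one, because the normal form is locally unique.

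Now let $\kappa_1=r(0)$. If $\kappa_1=0$, then $p_0$ is fixed. Otherwise suppose that $\kappa_1>0$; the other sign is treated in the same way. Continue $r$ from $0$ until $\kappa$ reaches $\kappa_1$ or $r(\kappa)$ reaches $0$. If $r(b)=0$ for some $b<\kappa_1$, then $r^{-1}$ maps $[0,\kappa_1]$ into itself. The orbit of $0$ under $r^{-2}$ would then increase strictly to a fixed point of $r^2$ that is not attracting, which is impossible.

Therefore $r$ maps $[0,\kappa_1]$ into itself. An increasing interval map whose fixed points are all attracting has exactly one, and every orbit converges to it. Applying this to $r^2$, we conclude that
\begin{equation}\label{conv}
R^n(p_0)\to p_*=R(p_*).
\end{equation}
The eigenvalues of $DR(p_*)$ are a number $\Lambda>\phi$ and $-\phi/\Lambda$. The first is positive because $R$ preserves the sides of $\cE$. Since $\cE$ is a Lipschitz graph over $\kappa$, the AA line crosses the stable manifold transversally at $p_0$.

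\section{Dynamic exponent}\label{exp}

We can find $\Lambda$ without locating $p_*$. The method is a Lefschetz formula for analytic transfer operators, in the spirit of Atiyah and Bott \cite{AB} and Ruelle \cite{Ruelle}. At $p_*$ we have $M'=M$. Put $S=Z(0)$, and define $M_a$ for all integers $a$ by $M_0=1$ and $M_a=M(a\beta)M_{a-1}$. Equation (\ref{Z}) gives
\begin{equation}\label{lattice}
Z(a+b\beta)=M_aSM_b^{-1},\qquad a,b\in\mathbb Z .
\end{equation}

The Fourier matrix elements of the operators (\ref{L}) are $\phi\int\chi(u)Z(u)e^{2\pi i(b-a\phi)u}du$, with $\chi=\chi_0$ or $\chi_1$ and with $Z$ acting on $V_m$. Writing $\tr_m$ for the trace on $V_m$, we obtain by Poisson summation
\[
\tr\cL_i=\phi^2\sum_{a}\chi_i(a\phi)\tr_mZ(a\phi),\qquad
\tr\cL_i^2=\phi\sum_{a,b}\chi_i(u)\chi_i(v)\tr_m[Z(v)Z(u)],
\]
where $u=a+b\beta$ and $v=b+a\beta$. By Eq.~(\ref{lattice}), $Z(a\phi)$ is conjugate to $S$, and $Z(v)Z(u)$ is conjugate to $S^2$. Thus
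\begin{equation}\label{local}
\tr\cL_1^j-\tr\cL_0^j=\gamma_j\tr_mS^j\qquad(j=1,2),
\end{equation}
with constants $\gamma_j$ that do not depend on $m$.

By Lidskii's theorem, each trace is the sum of the eigenvalues, counted with multiplicity. For $c\neq0$, the space of entire periodic functions splits into the finite-dimensional generalized eigenspace of $\cL_i$ at $c$ and a complement on which $\cL_i-c$ is bijective. The relation $\cL_1d=d\cL_0$ shows that $d$ respects these splittings. Hence the eigenvalues on the left of Eq.~(\ref{local}) cancel in pairs, except those of $\cL_1$ on $H_m$ and those of $\cL_0$ on $\ker d$.

For $m=0$ the surviving eigenvalues are $\phi$ and $-1$, by Eq.~(\ref{chi}). So $\gamma_1=\phi+1=\phi^2$ and $\gamma_2=\phi^2-1=\phi$. For $m=1,2$ the kernel vanishes, and
\begin{equation}\label{Lef}
\tr(\cL_1|H_m)=\phi^2\tr_mS,\qquad\tr(\cL_1^2|H_m)=\phi\tr_mS^2 .
\end{equation}

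Let $q=\tr S$, and recall that $\det S=-1$. On the two-dimensional space $H_1$, Eq.~(\ref{Lef}) gives
\[
\det(\cL_1|H_1)=\tfrac12\left[\phi^4q^2-\phi(q^2+2)\right]=\phi^2q^2-\phi .
\]
By Eq.~(\ref{area}), this determinant is $\pm\phi$. Hence $q^2=0$ or $q^2=2/\phi$. On $H_2$ the eigenvalues are $\Lambda$, $-\phi/\Lambda$ and, by Eq.~(\ref{ell}), $\phi$ twice. Since $\tr_2S=q^2+1$,
\[
\Lambda-\phi/\Lambda+2\phi=\phi^2(q^2+1).
\]
The choice $q=0$ gives $\Lambda=1$, contrary to $\Lambda>\phi$. Therefore $q^2=2/\phi$, and
\begin{equation}\label{main}
\Lambda^2-\phi^2\Lambda-\phi=0 .
\end{equation}
This is the value announced in Eq.~(\ref{z}). The second identity in Eq.~(\ref{Lef}) has not been used for $m=2$, and it provides a check: both sides equal $7\phi+4$.

We can now derive Eq.~(\ref{ids}). By Eq.~(\ref{conv}) and transversality, the point $E=E_c-\epsilon$ of the AA line needs $n=\ln(1/\epsilon)/\ln\Lambda+O(1)$ steps to arrive near a fixed compact piece of the unstable manifold on which $\rho>0$. Equation (\ref{rho}) then shows that $\phi^nN(\epsilon)$ lies between two positive constants. This is Eq.~(\ref{ids}), with $\phi^z=\Lambda$.

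\section{Finite-size scaling}\label{size}

Fix $y$ and put $\lambda_j=e^{y/F_j}$. Let $R_j$ be the transformation at $(\beta_j,\lambda_j)$. By Eq.~(\ref{params}), it leads to $(\beta_{j-1},\lambda_{j-1})$. For large $j$ it is defined on a fixed complex neighborhood of the closure of the orbit of $p_0$, where $R_j=R+O(\phi^{-j})$.

Two quantities are conserved. One is $F_j\rho$, by Eq.~(\ref{rho}). The other is the $x$-averaged trace around the ring. Indeed, the products around the old and new rings are $W(x+F_{j-1})W(x)^{-1}$ and $W(x+F_{j-1})^{-1}W(x)$, and these have equal traces. On the AA line at level $n$, the averaged trace is $P_n(E)$.

Choose analytic coordinates $(a,b)$ on a small complex bidisk around $p_*$, real on the real plane. Let the unstable manifold be $b=0$ and the stable one $a=0$, with $\rho>0$ for $a<0$. We use the graph transform \cite{KH}: near a saddle, maps close to $R$ take nearly flat graphs over the $a$-disk to such graphs, and contract the distance between them. By Eq.~(\ref{conv}) and transversality, a fixed number of steps takes a piece of the complex AA line to a nearly flat graph. We continue from level $n$ down to a large fixed level $j_0$.

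At level $j$, the height and slope of the graph are $O(\theta^j+\theta^{n-j})$ for some $\theta<1$. For fixed $j$ the graphs converge as $n\to\infty$. Label the points of the final graph by their coordinate $a$. Backward iteration contracts this coordinate, up to the errors $O(\phi^{-j})$, so the ancestor at level $j$ has first coordinate $O(\theta^j)$. The step at level $j$ therefore stretches the graph by
\[
\Lambda\,[1+O(\theta^j+\theta^{n-j})].
\]
The errors are summable uniformly in $n$. Each factor is nonzero, and it converges when either $j$ or $n-j$ is held fixed. It follows that $\Lambda^{-n}\,da/dE$ converges, locally uniformly in $a$, to a holomorphic function without zeros. Conservation of the trace shows that $P_n$, regarded as a function of $a$, also converges, to a holomorphic function $\mathcal P(a)$.

It remains to show that this window contains the lowest band. Fix a small $a_0>0$. At $(-a_0,0)$ the critical value of $\rho$ is positive. By continuity, for large $j_0$ and $n$ we have $F_n\rho>1$ at the energy labeled $-a_0$. This energy lies to the left of the band.

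For the other end, recall that images of the critical AA line accumulate on the unstable manifold. We can thus choose a point $p_1$ close to $(a_0/2,0)$ that descends from an energy $E>E_c$. It has $\rho=0$, and it inherits through $W^{-1}$ a continuous invariant line field. Because $\beta$ is irrational, $\rho=0$ means that the lifted angle of this field is periodic and invariant. In the monotone gauge of Sec.~\ref{fix}, the displacement from $p_1$ to $(a_0,0)$ is strictly positive. So the matrix at $(a_0,0)$ turns the field strictly clockwise. This property survives small changes of $(p,\beta,\lambda)$, and it implies $\rho\le0$. For large $j_0$ and $n$, no spectrum therefore lies to the right of the energy labeled $a_0$.

The lowest band is thus contained in $[-a_0,a_0]$, and $\mathcal P$ is not constant. Since $P_n$ increases from the left end of the band onward, its largest root at any height $c$ with $|c|\le2+2e^y$ converges to the largest root of $\mathcal P=c$ in that interval. This applies to the two ends of the band, so $\Lambda^n$ times the band width has a positive limit. It also applies to $E_n$, for each parity of $L$.

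At the limit of $E_n$ we have $\mathcal P'\neq0$. Otherwise, by Hurwitz's theorem, zeros of $P_n'$ would accumulate there. But these zeros are real and do not lie to the right of the left end of the band. That end stays at a positive distance in $a$ from $E_n$, because the two values of $P_n$ differ by at least $4$.

Hence $\Lambda^{-n}P_n'(E_n)$ has a finite positive limit for each parity. Since $L^z\sim5^{-z/2}\Lambda^n$, Eq.~(\ref{fs}) proves Eq.~(\ref{fss}). The two scaling curves seen in Ref.~\cite{Cestari} are accounted for by the two heights $2\pm2e^y$ in Eq.~(\ref{fs}).

The scaling variable is $y\simeq L(\Delta-2)/2$, and the dependence on it is not trivial. Aubry duality \cite{AA} gives $P_n(E;\lambda)=\lambda^LP_n(E/\lambda;1/\lambda)$. For even $L$ it follows that $f_s(\lambda)=\lambda^{1-L}f_s(1/\lambda)$, and therefore
\begin{equation}
\mathcal F_+(y)=e^{-y}\mathcal F_+(-y).
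\end{equation}
The transition is thus rounded on the scale $|\Delta-2|\sim1/L$, which is the finite-size statement of $\nu=1$.

\section{Conclusions}

We have proved finite-size scaling of the superfluid fraction for noninteracting bosons in the golden-ratio AA potential, and have found the dynamic exponent in closed form, Eq.~(\ref{z}). Two properties of the renormalization make this possible. It multiplies areas by exactly $-\phi$ while stretching energies by more than $\phi$, so the ground state is drawn to a fixed point. At that point the first two traces of the transfer operator depend on a single matrix $S$, and they determine both the trace of $S$ and $\Lambda$.

From Eq.~(\ref{main}), $\mu=\Lambda^3$ satisfies $\mu^2-(15+7\sqrt5)\mu-(2+\sqrt5)=0$. Multiplying by the conjugate polynomial gives Eq.~(\ref{quartic}). The three-step scaling factor of the spectral edge thus has the value conjectured by Koch and Koci\'c. The contracting eigenvalue gives $(-\phi/\Lambda)^3=-0.13757\ldots$, which also appears in Koch's numerical list \cite{Koch}. We have not needed, and have not proved, that $p_*$ is conjugate to his computer-assisted orbit.

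The scaling functions $\mathcal F_\pm$ are shown to exist, but we have no closed form for them. The results concern the bottom of the spectrum at the golden ratio, without interactions. For other quadratic irrationals, Eq.~(\ref{lattice}) would have to be replaced by a relation involving several matrices, and whether the exponent is then still explicit remains open.

\end{document}
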